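\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\er}{{\rm e}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\lc}{\lambda_{\rm c}}
\newcommand{\vt}{\vartheta}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cal}{\mathcal}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\ob}{\omega_{\rm B}}

\begin{document}

\title[Integers with at least two divisors in a short interval]
{Asymptotic formulae for integers with\\ at least two divisors in a short interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

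\begin{abstract}
We find an asymptotic formula for the number of integers $n\le x$ with at least
two divisors in $(y,z]$, in the whole range $y\le\sqrt x$, $z\le \er y$,
$z-y\to\infty$. For $z-y$ above the threshold $y/(\log y)^{\log16-1}$, the main
term involves a periodic function built from a random Bernoulli convolution.
We also obtain asymptotic formulae for the integers with exactly $r$ such divisors.
\end{abstract}

\maketitle

\section{Introduction}

An integer with a divisor in a short interval may have several. The order of
magnitude of the frequency with which this happens is known in wide ranges,
largely through work of Ford \cite{F}, where the history of the subject is
described. Our purpose is to obtain asymptotic formulae.

Let $\tau(n;y,z)$ be the number of divisors of $n$ in $(y,z]$. We write
$H(x,y,z)$, $H_r(x,y,z)$ and $H_2^*(x,y,z)$ for the number of $n\le x$ with
$\tau(n;y,z)\ge1$, $=r$ and $\ge2$ respectively. Throughout,
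$10\le y<z\le\er y$, $\log_k$ is the iterated logarithm, and
\begin{gather*}
z=\er^\eta y,\qquad \eta=(\log y)^{-\beta},\qquad
\beta=\log4-1-\frac{\Xi}{\sqrt{\log_2y}},\qquad u=\frac{\log x}{\log y},\\
\lam=\frac{1+\beta}{\log2},\qquad \lc=\frac1{\log2},\qquad
Q(\lam)=\lam\log\lam-\lam+1,\qquad \delta=Q(\lc).
\end{gather*}
Tenenbaum \cite{T84} found that the behavior of $H(x,y,z)$ changes near the
value $z=z_0(y)$ for which $\Xi=0$, and Hall \cite[Ch.~7]{Hall} gave an
asymptotic formula for $H(x,y,z)$ close to this point. For $y\le\sqrt x$ and
$z_0(y)\le z\le\er y$, Theorem~1 of \cite{F} states that
\begin{equation}\label{ford}
H(x,y,z)\asymp\frac{(\beta+1/\log_2y)\,x}{(\Xi+1)(\log y)^{Q(\lam)}}.
\end{equation}
In the same range, Ford and Tenenbaum \cite{FT} proved that
\begin{equation}\label{FT}
\frac{H_2^*(x,y,z)}{H(x,y,z)}\ll\frac{\Xi+1}{\sqrt{\log_2y}}.
\end{equation}
When $y\le x^{1/2-c}$ is large, Theorems 4 and 5 of \cite{F} give $H_1\asymp H$
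and a lower bound for $H_r/H$ $(r\ge2)$ which matches \eqref{FT}. Recently Ford,
Gabdullin and Pratt \cite{FGP} determined the order of the number of integers
with at least $r$ divisors in $(y,2y]$, uniformly in a wide range of $r$.
La Bret\`eche \cite{B} has also studied $H_r(x,y,z)$. We have not been able to
consult that article, and so we claim no priority for the orders of magnitude
implied below when $z<z_0(y)$, or for Theorem~\ref{T3} where its last factor
tends to~$1$.

We replace \eqref{FT} by an asymptotic formula, and extend the range down to
$z-y\to\infty$. To describe the main term, let $(v_i)$ be a Poisson process of
rate $\lam>\lc$ on $(0,\infty)$ and put $T=\sum\er^{-v_i}$. Given the $v_i$, let
$\mu$ be the law of $\sum\epsilon_i\er^{-v_i}$, where the $\epsilon_i$ are
independent and uniform in $\{0,1\}$. Let $f$ be the derivative of the
distribution function of $\mu$; at any given point it exists almost surely
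(Lemma~\ref{limit}). Define a measure $\mm$ on $(0,\infty)$ by
\begin{equation}\label{defm}
\int\psi\dd\mm=\frac{\er^{\gamma\lam}}{\beta}\,
\EE\Big[\ob(u-T)\,\psi(f(1))+\frac{\one_{u-1<T<u}}{u}\,
\psi\big(f(1)+f(u-1)\big)\Big],
\end{equation}
where $\psi(0)=0$ and $\ob$ is Buchstab's function, which vanishes below $1$.
For $u=\infty$ the second term is absent and $\ob(\infty)=\er^{-\gamma}$. Put
\[
s_j=\frac{\log\lam+2\pi ij}{\log2},\qquad
\widehat\mm(s)=\int W^s\dd\mm(W),\qquad
C(s)=\prod_p\Big(1-\frac1p\Big)^{\lam}\sum_{l\ge0}\frac{(l+1)^s}{p^l},
\]
and
\begin{equation}\label{Phi}
\Phi_r(\lam,u,t)=\frac1{\sqrt{2\pi\lam}\,\log2}\sum_{j\in\mathbb Z}
\frac{\Gamma(r-s_j)}{r!}\,C(s_j)\,\widehat\mm(s_j)\,\er^{-2\pi ijt}.
\end{equation}
Define $\Phi_2^*$ likewise, with $\Gamma(2-s_j)/s_j$ in place of
$\Gamma(r-s_j)/r!$.

\begin{thm}\label{T1}
Let $r\ge1$, $\lam_r=\min(2^r,8)$ and $\eps>0$. The function $\Phi_r$ extends to
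a continuous positive function on
$[\lc,\lam_r)\times[2,\infty]\times\mathbb R/\mathbb Z$. As $y\to\infty$ and
$\eta\to0$, uniformly for $y\le\sqrt x$ and $\lam\le\lam_r-\eps$, we have
\[
H_r(x,y,z)\sim\Phi_r(\lam,u,\lam\log_2y)\,
\frac{\beta x}{(\log y)^{Q(\lam)}\sqrt{\log_2y}}.
\]
The same statements hold for $H_2^*$ and $\Phi_2^*$, with $\lam_r$ replaced by $4$.
\end{thm}

\begin{thm}\label{T2}
Suppose that $y\to\infty$, $\eta\to\eta_0\in(0,1]$, $u\to u_0\in[2,\infty]$ and
$x/(yz)\to\kappa_0\in(0,\infty]$. For each $r\ge1$ there is a continuous,
positive, $1$-periodic function $\Psi_r$, depending only on
$r,\eta_0,u_0,\kappa_0$, such that
\[
H_r(x,y,z)\sim\Psi_r\Big(\frac{\log_2y}{\log2}\Big)
\frac{x}{(\log y)^\delta(\log_2y)^{3/2}}.
\]
The same holds for $H_2^*$, with a function $\Psi_2^*$. These functions are given
by \eqref{Psi}.
\end{thm}

We write $\Po(t)$ for a Poisson variable of mean $t$.

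\begin{thm}\label{T3}
If $y\le\sqrt x$, $z-y\to\infty$ and $\lam\ge4-o(1)$, then
\[
H_2^*(x,y,z)\sim H_2(x,y,z)\sim\frac3{\pi^2}\,x\eta^2\log(z-y)\;
\PP\big(\Po(4\log_2y)\le\lam\log_2y\big).
\]
\end{thm}

Any sequence of triples with $y\le\sqrt x$, $z\le\er y$ and $z-y\to\infty$ has a
subsequence to which one of these theorems applies. Thus $H_2^*$ and $H_2$ are
determined asymptotically in this whole range. With \eqref{ford}, we also see
that the restriction $y\le x^{1/2-c}$ can be removed from Corollary~2 of
\cite{FT}.

\begin{cor}\label{C4}
Let $r\ge2$. For $y_0(r)\le y\le\sqrt x$ and $z_0(y)\le z\le\er y$, we have
$H_r(x,y,z)/H(x,y,z)\asymp_r(\Xi+1)/\sqrt{\log_2y}$.
\end{cor}

The bound \eqref{FT} is non-trivial when $\Xi=o(\sqrt{\log_2y})$. There our main
term is known numerically to about six digits.

\begin{cor}\label{C5}
If $y\to\infty$, $y\le\sqrt x$ and $\beta\to\log4-1$, then
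\[
\limsup\Big|\,\frac{2\sqrt\pi\log2}{x}\,(\log y)^{Q(\lam)}\sqrt{\log_2y}\;
H_2^*(x,y,z)-1\Big|<1.1\cdot10^{-6}.
\]
\end{cor}

Two questions remain open here. We do not treat $r\ge3$ when $\lam\ge8$, and we
do not decide whether the periodic functions are constant. In particular, Hall
and Tenenbaum \cite[Ch.~2]{HT} conjectured that $H_r(x,y,2y)/H(x,y,2y)$ has a
positive limit as $x\to\infty$ and then $y\to\infty$. Theorem~\ref{T2} proves
this only along sequences for which $(\log_2y)/\log2$ converges modulo~$1$.

Our approach owes much to Green and Sawhney \cite{GS}. They found an asymptotic
formula for the proportion of permutations fixing a $k$-set, and announced one
for the multiplication table. From them we take the idea of a Poisson law whose
mean is a product of contributions from the largest and the smallest factors,
joined by a conditioned random walk. Their main term is also periodic, and its
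non-constancy is left open in \cite{GS}. The barrier for the walk and the
function $\sigma(a)$ below come from \cite{F}, and the counting in
Lemma~\ref{pivot} is in the spirit of \cite{FGK}. No result of \cite{GS} or
\cite{FGK} is used in the proofs.

\section{Auxiliary estimates}\label{S2}

As usual $p$ is a prime, $\tau(n)$ is the number of divisors of $n$, and
$P^+(n)$, $P^-(n)$ are its largest and smallest prime factors. We write
$\EE[F;\Cal A]$ for $\EE[F\one_{\Cal A}]$.

In the next two lemmas $(v_i)$ is a Poisson process on $(0,M]$, $M\ge2$, of rate
$\lam\in[1,8]$, with counting function $N$. We denote by $\PP_k,\EE_k$ the
conditioning on $N(M)=k$; this does not depend on the rate. Put
\[
Y(t)=t-N(t)\log2,\qquad Y_t^*=\sup_{[0,t]}Y,\qquad Y^*=Y_M^*,\qquad
D_k=k\log2-M .
\]
Cut $(0,M]$ into \emph{blocks} at $1,2,\dots,\lfloor M\rfloor-1$. With $j$
running over the left endpoints of the blocks, let
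\[
U_j=1+\sum_{v_i>j}\er^{(j-v_i)/2},\qquad U=U_0,\qquad
J_R=\sum_{j\ge R}\er^{Y(j)},\qquad J=J_0 .
\]

\begin{lem}
Put $c=b-t+k\log2$. For $b,c,t>0$ and $k\ge1$,
\begin{equation}\label{smirnov}
\PP\big(Y_t^*\le b\mid N(t)=k\big)
=1-\exp\Big\{-\frac{2bc}{k(\log2)^2}\Big\}+O\Big(\frac{b+c}k\Big).
\end{equation}
For all $b,t,k\ge0$,
\begin{equation}\label{ballot}
\PP\big(Y_t^*\le b,\ N(t)=k\big)\ll(b+1)(|c|+1)(t+1)^{-3/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\xi_1\le\dots\le\xi_k$ be the order statistics of $k$ independent uniform
variables on $[0,1]$. By Theorem~1 of \cite{F2}, if $u',v',w'>0$ and
$w'=u'+v'-k$, the probability that $\xi_i\ge(i-u')/v'$ for all $i$ is
$1-\er^{-2u'w'/k}+O((u'+w')/k)$. Apply this to the points $1-v_i/t$, with
$(u',v',w')=(c,t,b)/\log2$, to get \eqref{smirnov}.

Since $\PP(N(t)=k)\ll(t+1)^{-1/2}$, \eqref{ballot} is trivial if $b\ge t/2$ or
$t\le1$. Otherwise the event is empty unless $c\ge0$, in which case $k\gg t$ and
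we use \eqref{smirnov} with $b+1$ in place of $b$.
\end{proof}

\begin{lem}
For $b\ge1$, $c\ge0$ and $0\le\rho\le2$ we have
\begin{gather}
\EE[U;\ N(M)=k,\ Y^*\le b]\ll b(b+|D_k|)M^{-3/2},\label{b1}\\
\EE[U^2U_j;\ N(M)=k,\ Y^*\le b,\ Y(j)\ge b-c]
\ll\frac{b(c+1)^3(b+|D_k|)}{M^{3/2}(1+\min(j,M-j))^{3/2}},\label{b2}\\
\EE[U^2\er^{\rho Y(j)};\ N(M)=k]\ll M^{-1/2}
\er^{-j\{\lam(1-2^{-\rho})-\rho\}}.\label{b3}
\end{gather}
If $\lam(1-2^{-\rho})-\rho$ exceeds a positive constant, then
\begin{equation}\label{b4}
\EE[U^2J^\rho;\ N(M)=k]\ll M^{-1/2},\qquad \EE[U^2J^\rho]\ll1.
\end{equation}
\end{lem}

\begin{proof}
First omit the factors $U$ and $U_j$. Then \eqref{b1} is \eqref{ballot}. For
\eqref{b2}, sum over the $O(c+1)$ possible values of $N(j)$ and apply
\eqref{ballot} on $(0,j]$ and on $(j,M]$. The weight $\er^{\rho Y(j)}$ changes
the rate on $(0,j]$ to $\lam2^{-\rho}$ and produces the exponential factor in
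\eqref{b3}. After this change $N(M)$ is Poisson with mean at least $M/4$, whence
\eqref{b3}.

Now expand the product of the omitted factors as sums over at most three
distinct points. By the Mecke formula, the expectation of such a sum is an
integral of expectations for the process with these points added. The weights
have bounded integrals, and the added points change $k$ and $Y$ by $O(1)$. So the
bounds persist. Finally $J^\rho\ll\sum_j(j+1)^2\er^{\rho Y(j)}$, and \eqref{b4}
follows in the same way.
\end{proof}

\begin{lem}\label{close}
Let $\Cal C_r$ be the set of integers with divisors
$d_1<\dots<d_r\le\er^\eta d_1$. For $A\ge3$ and $r\le3$,
\begin{equation}\label{cl1}
\sum_{a\le A,\ a\in\Cal C_r}\frac1a\ll\eta^{r-1}(\log A)^6 .
\end{equation}
Moreover, with an absolute constant $C_0$,
\begin{equation}\label{cl2}
\sum_{y<d_1<d_2<d_3\le z}\frac1{[d_1,d_2,d_3]}\ll\eta^{2.1}(\log y)^{C_0}.
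\end{equation}
\end{lem}

\begin{proof}
The case $r=1$ is trivial. An element of $\Cal C_2$ is a multiple of some
$f_1f_2$ with $f_1<f_2\le\er^\eta f_1$, and $\sum1/f_2\le\eta$ for each $f_1$.
This settles $r=2$.

Given three divisors, let $d_0$ be their greatest common divisor. For
$\{i,j,l\}=\{1,2,3\}$ define $b_l=(d_i,d_j)/d_0$ and write $d_i=d_0a_ib_jb_l$.
Comparing exponents, we see that $(a_i,b_i)=1$ and
$[d_1,d_2,d_3]=d_0\prod a_ib_i$. The fractions $a_i/b_i=d_i/(d_0b_1b_2b_3)$ are
distinct, and their logarithms differ by at most $\eta$. Call $ab$ the height of
$a/b$. Distinct fractions of comparable size and height at most $X$ have
logarithms $\gg1/X$ apart. Hence the two fractions of largest height have height
$\gg1/\eta$. Given the remaining one, there are $\ll\eta X$ choices of height at
most $X$ for each of them, when $X\gg1/\eta$. Dyadic summation gives \eqref{cl1}
for $r=3$.

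For \eqref{cl2}, put $V=\eta^{-1/8}$. Suppose first that all $a_i\le V$. By the
above, all $b_i\gg1/(\eta V^2)$. Given $d_0$ and the $a_i$, each $\log b_i$ lies
in an interval of length $O(\eta)$. The contribution is therefore
$\ll(\eta V^2)^3(\log y)^4$.

If instead, say, $a_3>V$, the sum over $a_3$ is $\ll1/V$. Put $v=d_0b_3$,
$f_1=a_1b_2$ and $f_2=a_2b_1$. Then $f_1,f_2$ are distinct integers in
$(y/v,z/v]$, so $y/v\gg1/\eta$. By H\"older's inequality the remaining sum is
\[
\le\sum_v\frac{\tau(v)}v\Big(\sum_{y/v<f\le z/v}\frac{\tau(f)}f\Big)^2
\ll\eta^{2-1/40}(\log y)^{O(1)}.\qedhere
\]
\end{proof}

\section{Decomposition and outline of the proof}\label{S3}

It suffices to argue along sequences for which $\lam\to\lam_0$, $u\to u_0$ and
$\eta\to\eta_0$. Except in the first step of Section~\ref{S7}, we assume that
$\beta$ is bounded, and we require only $x\ge y^2/\log y$. Put
\[
\ell=\log z,\qquad L=\log_2y,\qquad \kappa=x/(yz),\qquad
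\vt_0=\er^{-\sqrt\ell}.
\]
A quantity is \emph{negligible} if it is $\ll_A\ell^{-A}$ for every $A$. The
symbol $\eps_B$ denotes a quantity independent of $y$ which tends to $0$ as
$B\to\infty$. Let $\varphi$ be the indicator function of $\{r\}$ or of
$[r,\infty)$, where $r\ge1$ is fixed, and let
$H_\varphi=\sum_{n\le x}\varphi(\tau(n;y,z))$.

\begin{lem}\label{transfer}
Up to a factor $1+o(1)$ and a negligible error,
\[
\frac{H_\varphi}x=\frac1\ell\int_{\vt_0}^1\sum_{P^+(m)\le z}\
\sum_{\iota=1,2}\frac{G_\iota\,\varphi(X_\iota)}m\dd\vt,
\]
where $X_1=\tau(m;y,z)$, $X_2=X_1+\tau(m;\kappa\vt y,\kappa\vt z)$, and
\[
G_1=\frac{m\ell}x\,\big|\{1<q\le x/m:P^-(q)>z\}\big|,\qquad
G_2=\frac{\ell}{\log x}\,\one_{\er^{\sqrt\ell}<\vt x/m\le z}.
\]
\end{lem}

\begin{proof}
The term $\iota=1$ counts the $n$ with $P^+(n)>z$ according to their largest
divisor $m$ with $P^+(m)\le z$.

Call a prime large if it exceeds $\er^{\sqrt\ell}$. For all but a negligible
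proportion of $n\le x$, we have $n>\vt_0x$, no large prime divides $n$ twice, and
the large primes account for all but a factor at most $\exp(\ell^{3/4})$ of $n$.
The last assertion follows from Rankin's method. We may therefore count the $n$
with $P^+(n)\le z$ by writing $n=mp$, with $p$ large, and attaching the weight
$\log p/\log x$. For $p\nmid m$, pairing each divisor containing $p$ with its
complement gives
\[
\tau(mp;y,z)=\tau(m;y,z)+|\{d\mid m:\ mp/z\le d<mp/y\}|.
\]
The right side is a step function of $p$ with $O(\tau(m))$ jumps. By the prime
number theorem, the sum over $p$ with weight $\log p$ may be replaced by an
integral, with an error $\ll\tau(m)(x/m)\exp(-c\ell^{1/4})$. The total error is
negligible compared with $x$. Finally put $mp=\vt x$.
\end{proof}

By Chapter III.6 of \cite{Ten}, the number of $q\le X$ with $P^-(q)>z$ is
$\{X\ob(\log X/\ell)-z\}/\ell+O(X/\ell^2)$ for $X\ge z$. So the $G_\iota$ are
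bounded. If $\log m/\ell\to T\notin\{u_0-1,u_0\}$, they tend to the two weights
in \eqref{defm}, with $u=u_0$.

If $\eta_0=0$ we set $w=\eta^{-2}$. If $\eta_0>0$ we let $w$ be any function with
$w\to\infty$ and $w\le\ell$. Write $m=am'$, where $a$ is the product of the prime
powers $p^l\,\|\,m$ with $p\le w$ or $l\ge2$. By Rankin's method, the terms with
$a>\exp(L^3)$ are negligible, and we omit them. Define
\[
g_1(\xi)=\tau(a;y\er^{-\xi},z\er^{-\xi}),\qquad
g_2(\xi)=g_1(\xi)+g_1(\xi-\log\kappa\vt).
\]
Let $\sigma=\sigma(a)$ be the measure of $\{g_1>0\}$ and put $E=\{g_2>0\}$. Then
$\eta\le\sigma\le\min(\eta\tau(a),\log a+\eta)$. The set $E$ lies in
$[\ell/2,\infty)$, is covered by $O(\sigma/\eta)$ intervals of length $\eta$, and
is contained in two intervals of length $\log a+\eta$.

Let $M=\sum_{w<p\le z}1/p$. Divide $(0,M]$ into consecutive intervals of lengths
$1/p$, taking the primes in decreasing order, and let $p(v)$ be the prime whose
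interval contains $v$. Then $t(v):=\log p(v)/\ell\asymp\er^{-v}$, and
\begin{equation}\label{tv}
t(v)=\er^{-v}+O\big(\er^{-c\sqrt\ell}\big)\qquad(v\ll1).
\end{equation}
Given points $v_1,\dots,v_k$, we take $m'=\prod p(v_i)$. Let $\Cal D$ be the
event that these primes are distinct and do not divide $a$. For
$I\subset\{1,\dots,k\}$ put $S_I=\sum_{i\in I}\log p(v_i)$. On $\Cal D$ we have
$X_\iota=\sum_Ig_\iota(S_I)$, and we use this as the definition off $\Cal D$. The
terms of the double sum in Lemma~\ref{transfer} with given $a$, and with $m'$
having $k$ prime factors, add up to
\begin{equation}\label{untilted}
\frac{M^k}{a\,k!}\,\Cal E,\qquad
\Cal E=\Cal E(a,k,\vt):=\sum_{\iota=1,2}\EE_k[G_\iota\varphi(X_\iota);\Cal D].
\end{equation}

Give the Poisson process a rate $\lam_*$, to be chosen, and put
\begin{gather*}
s=\frac{\log\lam_*}{\log2},\qquad Z=\frac{2^k\sigma}\ell,\qquad
D=\log\frac\ell\sigma-M=\log\frac{\log w}\sigma+o(1),\\
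\alpha=1+\frac{\log a}{\log w},\qquad
\varpi(a)=\frac{(\sigma/\eta)^s}{a(\log w)^{\lam_*}},\qquad
\Cal K=\ell^{\lam_*-1}(\eta/\ell)^s .
\end{gather*}
Note that $D_k=D+\log Z$, and that $\sum_a\varpi(a)\ll1$ because $2^s=\lam_*$.
Since $\er^M\sim\ell/\log w$ and $\lam_*^{-k}=(\sigma/\ell)^sZ^{-s}$, we obtain,
up to a factor $1+o(1)$ and a negligible error,
\begin{equation}\label{basic}
\frac{H_\varphi}x=\Cal K\int_{\vt_0}^1\sum_a\varpi(a)\sum_{k\ge0}
\PP(N(M)=k)\,Z^{-s}\,\Cal E(a,k,\vt)\dd\vt .
\end{equation}
For Theorem~\ref{T1} we take $\lam_*=\lam$, so that
$\Cal K\sim(\log y)^{-Q(\lam)}$. For Theorem~\ref{T2} we take $\lam_*=\lc$, and
for Theorem~\ref{T3} we take $\lam_*=\min(\lam,4)$.

We call $(a,\vt)$ \emph{regular} if $g_2\le1$ everywhere and
$\xi_1+\xi_2=\xi_3$ has no solution in $E$.

\begin{lem}\label{regular}
Fix $c,\eps>0$ and let $3\le A\le\exp(L^3)$. Give $(a,\vt)$ the weight
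$\tau(a)^ca^{-1}\dd\vt$. The irregular pairs with $a\le A$ have total weight
$\ll\eta^{1-\eps}(\log A)^{O(1)}$. Those with $\max g_2\ge3$ have total weight
$\ll\eta^{2-\eps}(\log A)^{O(1)}$.
\end{lem}

\begin{proof}
The two terms of $g_2$ overlap only for $\vt$ in a set of measure
$\ll\eta\tau(a)^2$. If $\max g_2\ge r$ with $r\in\{2,3\}$, then either
$a\in\Cal C_r$, or there is an overlap and $a\in\Cal C_{r-1}$. A solution of
$\xi_1+\xi_2=\xi_3$ confines $\log\vt$ to $O(\tau(a)^3)$ intervals of length
$O(\eta)$, since a relation in which $\vt$ cancels would give $\log y\ll L^3$.
Now use \eqref{cl1} and H\"older's inequality.
\end{proof}

The quantity $Z$ is roughly the expected number of sums $S_I$ in $E$. In
Section~\ref{S4} we show that, for Theorems \ref{T1} and \ref{T2}, only the terms
with $Z\asymp1$ and $J\ll1$ matter. In Section~\ref{S5} we show that the $S_I$
then fall in $E$ like the points of a Poisson process, whose intensity is
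determined by the largest primes. The sum \eqref{basic} is evaluated in
Section~\ref{S6}. In Theorem~\ref{T3} the terms with $Z\to0$ dominate, and a
second moment is enough.

\section{Estimation of the exceptional terms}\label{S4}

Let $\PP',\EE'$ denote conditioning on the number of points in each block. These
numbers determine $J$, and determine each $U_j$ up to a bounded factor. Label the
points block by block, in random order within each block. They are then
independent, and uniform in their blocks. If $j(i)$ is the left endpoint of the
block of $v_i$, put $\Lambda_i=2^{-i}\er^{j(i)}$. Then
\begin{equation}\label{Lam}
\sum_i\Lambda_i\le J,\qquad\sum_{i>2R}\Lambda_i\le(\er/4)^R+J_R .
\end{equation}
A tuple $(I_1,\dots,I_q)$ of subsets of $\{1,\dots,k\}$ has a $q\times k$
incidence matrix. Its \emph{pivots} $i_1<\dots<i_d$ are the indices of the
columns which are not in the span of the preceding columns.

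\begin{lem}\label{pivot}
Let $E_1,\dots,E_q\subset[\ell/3,\infty)$ each be covered by $O(\sigma/\eta)$
intervals of length $\eta$. The $\EE'$-expected number of tuples with pivots
$i_1,\dots,i_d$ and with $S_{I_l}\in E_l$ for all $l$ is
\[
\ll_qZ^d\Lambda_{i_1}\cdots\Lambda_{i_d}.
\]
It vanishes unless $\Lambda_{i_1}\ll2^{-i_1}U^2$. If $d<q$ and the $I_l$ are
required to be distinct, the bound may be multiplied by $(1-2^{-q})^{k-i_d}$.
\end{lem}

\begin{proof}
Fix a tuple, and condition on the points other than the pivots. Choose $d$ rows
giving a non-singular minor on the pivot columns. The corresponding conditions
confine $(\log p(v_{i_l}))_{l\le d}$ to $O_q((\sigma/\eta)^d)$ cubes of side
$\eta$. Since $w\ge\eta^{-2}$, the Brun--Titchmarsh inequality shows that
$\log p(v_i)$ lies in a given interval of length $\eta$ with probability
$\ll\eta\er^{j(i)}/\ell$. So the tuple is counted with probability
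$\ll_q\prod_l(\sigma\er^{j(i_l)}/\ell)$.

A subspace of dimension $l$ contains at most $2^l$ vectors with entries in
$\{0,1\}$. Hence there are $\ll_q\prod_l2^{k-i_l}$ tuples with the given pivots,
and the first bound follows. The second assertion holds because
\[
\tfrac13\le S_{I_1}/\ell\ll\sum_{i\ge i_1}\er^{-v_i}\le\er^{-j(i_1)/2}U .
\]

Finally let $d<q$. The column space projects bijectively onto some $d$
coordinates. If it contained $2^d$ vectors with entries in $\{0,1\}$, each other
coordinate would be a linear form sending $\{0,1\}^d$ into $\{0,1\}$. Such a form
is zero or a coordinate, so some $I_l$ would be empty or repeated. Thus each
column after $i_d$ has at most $2^d-1$ possible values.
\end{proof}

Let $\nu$ be the number of $I$ with $S_I\in E$. Two distinct non-empty sets have
rank $2$. Three such sets have rank $3$ unless one is the disjoint union of the
others, which cannot happen for sets counted by $\nu$ if $(a,\vt)$ is regular.
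Therefore
\begin{equation}\label{mom}
\EE'\binom\nu q\ll Z^qU^2J^{q-1}
\qquad\text{for $q=1,2$, and for $q=3$ if $(a,\vt)$ is regular.}
\end{equation}

\begin{lem}
We have
\begin{align}
\PP(\nu\ge1,\ N(M)=k)&\ll\alpha(1+|D|)L^{-3/2}\min(1,Z)(1+|\log Z|)^3,
\label{up1}\\
\PP(\nu\ge1,\ J>B,\ N(M)=k)&\le\eps_B\,\alpha(1+|D|+|\log Z|)L^{-3/2}.
\label{up2}
\end{align}
\end{lem}

\begin{proof}
We first claim that, for each $j$,
\begin{equation}\label{bar}
\PP'(\nu\ge1)\ll\alpha U^2U_j\min\big(Z,\er^{-Y(j)}\big).
\end{equation}
The bound involving $Z$ is in \eqref{mom}. If $S_I\in E$, then the part of $S_I$
coming from the points $v_i\le j$ lies in one of two intervals of length
$\sigma'\asymp\alpha U_j\ell\er^{-j}$, with right endpoints at least $\ell/2$. If
$\sigma'>\ell/6$ the other bound is trivial. Otherwise we apply
Lemma~\ref{pivot} to these $N(j)$ points, with $q=1$ and $\sigma'$ in place of
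$\sigma$, and obtain $\ll2^{N(j)}\sigma'U^2/\ell$. This proves \eqref{bar}.

Suppose that $b-1\le\max_jY(j)<b$, where $b\ge1$ is an integer. Then
$Y^*\le b+2$. Apply \eqref{bar} at a $j$ where the maximum is attained, use
\eqref{b2}, and sum over $j$. This case contributes
\[
\ll\alpha L^{-3/2}\,b\,(b+|D|+|\log Z|)\min(Z,\er^{-b}).
\]
Summing over $b$ gives \eqref{up1}. Summing \eqref{b2} over $c$ gives
\begin{equation}\label{local}
\EE[\er^{Y(j)};\ N(M)=k,\ Y^*\le b]\ll_b
\frac{1+|D_k|}{M^{3/2}(1+\min(j,M-j))^{3/2}}.
\end{equation}
For \eqref{up2}, use the previous bound for large $b$, and \eqref{local} with
Markov's inequality for the remaining $b$.
\end{proof}

We next bound the contribution of irregular pairs, using the form
\eqref{untilted}. The sums $\sum_k(2M)^k\EE_k[U^2]/k!$ and
$\sum_k(4M)^k\EE_k[U^2J]/k!$ are $\er^{2M}$ and $\er^{4M}$ times expectations
for the rates $2$ and $4$. So they are $\ll\ell^2$ and $\ll\ell^4$, by
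\eqref{b4}. If $X_2\ge3$, then either $\nu\ge2$, or $\nu=1$ and $\max g_2\ge3$.
By \eqref{mom} and Lemma~\ref{regular}, the irregular pairs contribute to
$H_\varphi/x$ at most
\begin{equation}\label{irr}
\eta^2\ell^{o(1)}\quad\text{for any $r$},\qquad\qquad
\eta^3\ell^{1+o(1)}\quad\text{for $r\ge3$}.
\end{equation}

\begin{prop}\label{tail}
Suppose that $\lam_0<\lam_r$, and choose $\lam_*$ as for Theorem \ref{T1} or
\ref{T2}. Put
\[
\Cal S=1+\beta L+\sum_a\varpi(a)\,\alpha\,(1+|D|).
\]
The terms with $|\log Z|>B$ contribute at most $(\eps_B+o(1))\Cal SL^{-3/2}$ to
the integral in \eqref{basic}.
\end{prop}

\begin{proof}
For given $a$, the values of $Z$ form a geometric progression of ratio $2$. Since
$s>\frac12$, \eqref{up1} deals with $Z>\er^B$. If $\lam_0<2$, then $s$ is bounded
away from $1$ and \eqref{up1} also deals with $Z<\er^{-B}$.

Let $\lam_0\ge2$, so that $r\ge2$ and $\Cal S\gg L$. By convexity,
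$2\beta>Q(\lam)$ for $2\le\lam\le4$, and $3\beta-1>Q(\lam)$ for $4\le\lam\le8$.
Hence \eqref{irr} allows us to discard the irregular pairs. Take $\rho=\frac12$,
$1$ or $2$ according as $\lam_0$ lies in $[2,\frac52]$, $(\frac52,4)$ or $[4,8)$.
Then $\rho\le\min(r,3)-1$, $\lam_0(1-2^{-\rho})>\rho$ and $\lam_0<2^{1+\rho}$.
For regular pairs $X_2=\nu$, and \eqref{mom} gives
$\PP'(\nu\ge r)\ll ZU^2(ZJ)^\rho$. By \eqref{b4}, the terms with $Z<\er^{-B}$
contribute
\[
\ll L^{-1/2}\sum_a\varpi(a)\sum_{k:\,Z<\er^{-B}}Z^{1+\rho-s}\le\eps_BL^{-1/2}.
\qedhere
\]
\end{proof}

\section{Estimation of the main terms}\label{S5}

In this section $P^+(a)\le w$, $k/M\to\lam_1\in[\lc,8)$ and $D_k\to\infty$. We
work with the measure
\[
\QQ=(M/D_k)\,\PP_k .
\]
We may apply Section~\ref{S2} with the rate $k/M$, for which
$\PP(N(M)=k)\asymp M^{-1/2}$.

Define measures $\QQ_b$ on configurations in $(0,\infty)$ as follows. If
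$\lam_1>\lc$, restrict the Poisson law of rate $\lam_1$ to $\{\sup Y\le b\}$ and
divide by $\lam_1\log2-1$. If $\lam_1=\lc$, then $Y$ is a martingale without
upward jumps under the Poisson law, and so
\[
\frac2{\log2}\,(b-Y(R))\,\one_{Y_R^*\le b}
\]
is a non-negative martingale in $R$. We take it as the density of $\QQ_b$ on the
points in $(0,R]$. In both cases $\QQ_b$ increases with $b$, and we call the
limit $\QQ_\infty$. We define $\mm$ by \eqref{defm} with the parameters
$\lam_1,u_0$, and with $\QQ_\infty$ in place of $\beta^{-1}\EE$. For
$\lam_1>\lc$ this is the measure of the introduction.

Let $T_y=\sum t(v_i)$, and let $\mu_y$ give mass $2^{-k}$ to each point
$S_I/\ell$. Put $\chi_h(t)=h^{-1}\max(0,1-|t|/h)$.

\begin{lem}\label{limit}
Fix $b\ge1$ and $h,\xi,\xi'>0$.

{\rm(i)} We have $\QQ[U+J;Y^*\le b]\ll_b1$,
$\QQ(\Cal D^c,\,Y^*\le b)\to0$, and
\[
\lim_{R\to\infty}\limsup_{y\to\infty}\QQ[J_R;Y^*\le b]=0.
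\]

{\rm(ii)} The law of $(T_y,\mu_y*\chi_h(\xi),\mu_y*\chi_h(\xi'))$ under
$\QQ(\,\cdot\,;Y^*\le b)$ converges weakly to that of
$(T,\mu*\chi_h(\xi),\mu*\chi_h(\xi'))$ under $\QQ_b$.

{\rm(iii)} $\QQ_\infty$-almost everywhere, $T\ne\xi$ and $f(\xi)$ exists. In
particular $\mu*\chi_h(\xi)\to f(\xi)$ as $h\to0$.
\end{lem}

\begin{proof}
(i) The first bound follows from \eqref{b1} and \eqref{local}. By the Mecke
formula and \eqref{ballot}, $\QQ(\Cal D^c,Y^*\le b)\ll_b\sum_{p>w}p^{-2}$. By
\eqref{local}, the terms of $J_R$ with $j\le M-R$ contribute $\ll_bR^{-1/2}$. For
$j>M-R$ we have $\er^{Y(j)}\le\er^{-D_k}2^{N(M)-N(j)}$. Summing over the values
of $N(M)-N(j)$ and applying \eqref{ballot} on $(0,j]$, we find that these terms
contribute $\ll_{b,R}\er^{-D_k}$.

(ii) Removing the points $v_i>R$ changes the three variables by
$O_h(\er^{-R/2}U)$. By (i) and \eqref{tv}, it suffices to prove that
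$\QQ[F;Y^*\le b]\to\QQ_b[F]$ for bounded functions $F$ of the points in $(0,R]$.
Fix $R'\ge R$. Under $\PP_k$, the points in $(0,R']$ have density
\[
\er^{\lam_1R'}\frac{k!}{(k-i)!}(\lam_1M)^{-i}(1-R'/M)^{k-i},\qquad i=N(R'),
\]
with respect to the Poisson law of rate $\lam_1$. This tends to $1$ and is
$\ll_{R'}2^i$.

If $\lam_1>\lc$, then \eqref{b3} with a small $\rho$ shows that $Y$ exceeds $b$
after $R'$ with probability $\ll\er^{-cR'}$. Letting $R'\to\infty$ proves the
claim.

If $\lam_1=\lc$, then $D_k=o(M)$. Condition on the points in $(0,R']$, with
$Y^*_{R'}\le b$. By \eqref{smirnov}, $M/D_k$ times the probability that
$Y^*\le b$ is
\[
\frac2{\log2}\,(b-Y(R'))+O(1)
\]
for large $y$, with an absolute implied constant. It is always $\ll_b1+i$. Hence
all limit points of $\QQ[F;Y^*\le b]$ are $\QQ_b[F]+O(\PP(Y^*_{R'}\le b))$. The
error tends to $0$ as $R'\to\infty$, because a centered random walk is unbounded
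above.

(iii) By the theorems of Lebesgue and Fubini, the assertion holds for almost
every $\xi$. Translating all the points by $\eps$ dilates $T$ and $\mu$ by
$\er^{-\eps}$. It also maps $\QQ_\infty$ to a multiple of its restriction to
$\{N(\eps)=0\}$. Given $\xi$, choose $\eps$ arbitrarily small such that the
assertion holds at $\xi\er^\eps$.
\end{proof}

For $E'\subset E$, let $\nu_0(E')$ be the number of $I$ with $S_I\in E'$, and put
\begin{equation}\label{nuh}
\nu_h(E')=\int\nu_0(E'+\ell t)\chi_h(t)\dd t
=\frac{2^k}\ell\int_{E'}(\mu_y*\chi_h)(\xi/\ell)\dd\xi\qquad(0<h\le\tfrac16).
\end{equation}

\begin{lem}\label{compare}
Fix $q$ and $B$, and suppose that $Z\ll1$. Let $E_1,\dots,E_q\subset E$ be unions
of $O(\tau(a))$ intervals. Let $\Cal N$ be the number of tuples of distinct sets
with $S_{I_l}\in E_l$ for all $l$. Let $F$ be a function of the $t(v_i)$, bounded
and Lipschitz in each variable, uniformly in $y$. Put $Z_q=Z^{\min(q,2)}$.

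For fixed $h_1,\dots,h_q\in(0,h]$, both $\Cal N$ and $\prod\nu_{h_l}(E_l)$ have
integral $O(Z_q)$ over $\{J\le B\}$ for large $y$, with a constant independent of
the $h_l$. Moreover
\begin{equation}\label{cmp}
\limsup_{y\to\infty}Z_q^{-1}\Big|\QQ\Big[F\Big(\Cal N-\prod_l\nu_{h_l}(E_l)\Big);
J\le B\Big]\Big|\le\eps(h),
\end{equation}
where $\eps(h)\to0$ as $h\to0$. Also
$\QQ[\Cal N;\Cal D^c,J\le B]=o(Z_q)$.
\end{lem}

\begin{proof}
Note that $J\le B$ implies $Y^*\le\log B+2$. For $\mathbf c\in[-h,h]^q$, define
$\Cal N(\mathbf c)$ like $\Cal N$, with $E_l+\ell c_l$ in place of $E_l$. A single
set $I$ contributes $\ll Z2^{-k}/h_l$ to $\nu_{h_l}(E_l)$. Hence
$\prod\nu_{h_l}(E_l)$ differs by $o(Z^q)$ from an average of
$\Cal N(\mathbf c)$. The upper bounds now follow from Lemma~\ref{pivot} and
\eqref{Lam}. It remains to compare $\Cal N(\mathbf c)$ with $\Cal N$.

Fix $R$. By Lemma~\ref{pivot}, the tuples whose first $2R$ columns have rank less
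than $q$ contribute $\ll Z_q\{(\er/4)^R+J_R+o(1)\}$ to $\EE'\Cal N(\mathbf c)$.
Indeed, either $i_d>2R$, or $d<q$ and we gain $(1-2^{-q})^{k-2R}$. By
Lemma~\ref{limit}(i), these tuples may be discarded if we finally let
$R\to\infty$.

Consider one of the remaining tuples, of which there are at most $2^{qk}$. Let
$A$ be the invertible matrix formed by its pivot columns, and condition on the
other points. Since $\Lambda_i\le B$, we have $v_i\ll_{i,B}1$. So the vector
$\mathbf t=(\er^{-v_{i_l}})_{l\le q}$ has a bounded Lipschitz density on a box,
and by \eqref{tv}
\[
(S_{I_l}/\ell)_{l\le q}=A\mathbf t+\mathbf s+O\big(\er^{-c\sqrt\ell}\big),
\]
where $\mathbf s$ depends only on the other points. The last term may be ignored,
because $\tau(a)\er^{-c\sqrt\ell}$ is negligible. The tuple is counted with
conditional probability $\ll_R(\sigma/\ell)^q$.

The substitution $\mathbf t\mapsto\mathbf t+A^{-1}\mathbf c$ turns the condition
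for $\Cal N(\mathbf c)$ into that for $\Cal N$. It changes the conditional
expectation by $O_R(h(\sigma/\ell)^q)$, unless the set
$A^{-1}(\prod E_l/\ell-\mathbf s)$ comes within $O(h)$ of the boundary of the
box. As $E/\ell$ lies within $o(1)$ of two points, this exception confines some
coordinate of $A^{-1}\mathbf s$, say the $l$th, to $O(1)$ intervals of length
$O(h)$.

Fix $R'>2R$. If some column $\mathbf e_i$ with $2R<i\le R'$ has
$(A^{-1}\mathbf e_i)_l\ne0$, integration over $v_i$ shows that the exception has
probability $O_{R'}(h)$. A hyperplane contains at most half of $\{0,1\}^q$, so
the proportion of tuples with no such column is at most $2^{2R-R'}$. The total
change is therefore $\ll_RZ^q\{2^{-R'}+O_{R'}(h)\}$. Letting $h\to0$,
$R'\to\infty$ and $R\to\infty$ in turn gives \eqref{cmp}.

For the last assertion we use the same remaining tuples. A repeated prime
involving a pivot has negligible probability. A repetition among the other points
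has $\QQ$-measure $o(1)$ by Lemma~\ref{limit}(i), and the conditional bound
$\ll_R(\sigma/\ell)^q$ still applies.
\end{proof}

Define
\[
\Cal L(\zeta)=\frac12\int\big(1-\zeta^{g_2(\xi)}\big)\dd\xi,\qquad
\Pi_\varphi(t)=\sum_{i\ge1}\varphi(i)\,[\zeta^i]\,\er^{-t\Cal L(\zeta)},
\]
where $[\zeta^i]$ extracts a Taylor coefficient. Thus $\Pi_\varphi(t)$ is the
mean of $\varphi$ under a compound Poisson law. Note that
$\sigma/2\le\Cal L(0)\le\sigma$.

\begin{prop}\label{main}
We have $\int\min(1,W)\dd\mm(W)<\infty$. If $\alpha\ll1$ and $Z\asymp1$, then
\[
\frac MD\,\Cal E(a,k,\vt)
=\er^{-\gamma\lam_1}\int\Pi_\varphi(2^kW/\ell)\dd\mm(W)+o(1).
\]
\end{prop}

This holds along every sequence as in this section, and therefore uniformly.

\begin{proof}
Fix $\iota$ and $B$. Put $E_i=\{g_\iota=i\}$ for $1\le i\le r$, and
$E_{r+1}=\{g_\iota>r\}$. Then
$\varphi(X_\iota)=\varphi(\sum_ii\,\nu_0(E_i))$. Pass to a subsequence along
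which the numbers $2^k|E_i|/\ell$ converge. By Lemma~\ref{compare} we may also
assume that, under $\QQ(\,\cdot\,;J\le B)$, the joint law of $T_y$, the
$\nu_0(E_i)$ and all the $\nu_{1/m}(E_i)$, $m\ge6$, converges weakly. Denote the
limits by $T$, $\nu_{0,i}$ and $\nu_{1/m,i}$.

By \eqref{cmp} with $q=2$ and $F=1$, the sequence $(\nu_{1/m,i})_m$ is Cauchy in
$L^2$. It is bounded in every $L^q$, so it converges in every $L^q$ to some
$V_i$. Now apply \eqref{cmp} with $F=\psi(T_y,(\nu_{1/m}(E_i))_i)$, where $m$ is
fixed and $\psi$ is bounded and Lipschitz. This is permissible by \eqref{nuh}.
Letting $h\to0$ and then $m\to\infty$, we obtain
\[
\int\psi(T,\mathbf V)\prod_i\nu_{0,i}(\nu_{0,i}-1)\cdots(\nu_{0,i}-q_i+1)
=\int\psi(T,\mathbf V)\prod_iV_i^{q_i}
\]
for all $q_i\ge0$. Poisson laws are determined by their moments. So, given
$(T,\mathbf V)$, the $\nu_{0,i}$ are independent Poisson variables with means
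$V_i$.

Let $P(\mathbf V)$ be the resulting conditional mean of $\varphi$; it is
continuous, with values in $[0,1]$. Let $G(T)$ be the limit of $G_\iota$. By
Lemma~\ref{limit}, the discontinuities of $G$ and the event $\Cal D^c$ have no
effect in the limit. We have thus shown that
\[
\QQ[G_\iota\varphi(X_\iota);\Cal D,J\le B]
-\QQ\big[G(T_y)P\big((\nu_h(E_i))_i\big);J\le B\big]\to0
\]
as $y\to\infty$ and then $h=1/m\to0$.

If $u_0=\infty$ then $G_2\to0$, and we need only $\iota=1$. If $u_0>2$, the two
terms of $g_2$ have disjoint supports. In all relevant cases \eqref{nuh} gives
\[
\nu_h(E_i)=\frac{2^k|E_i|}{\iota\,\ell}\,W_h+o(1),
\]
where $W_h=\mu_y*\chi_h(1)$ if $\iota=1$, and
$W_h=\mu_y*\chi_h(1)+\mu_y*\chi_h(u_0-1)$ if $\iota=2$. Suppose that we replace
$\{J\le B\}$ by $\{Y^*\le b\}$. By Lemma~\ref{limit}(ii) and (iii), the second
integral then tends to the corresponding integral $\Cal I_b$ against $\QQ_b$,
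with $W_h$ replaced by $f(1)$ or $f(1)+f(u_0-1)$.

Now $\QQ(Y^*\le b,J>B)\ll_b1/B$. Hence the limit points of
$\QQ[G_\iota\varphi(X_\iota);\Cal D,J\le B]$ lie between $\Cal I_b-O_b(1/B)$ and
$\Cal I_{\log B+2}$. By \eqref{up2}, the event $J>B$ contributes at most
$\eps_B$. Letting $B\to\infty$ and then $b\to\infty$, we get
$\QQ[G_\iota\varphi(X_\iota);\Cal D]\to\Cal I_\infty$, which is finite by
\eqref{up1}.

The case $\varphi=\one_{[1,\infty)}$ shows that $\min(1,W)$ is $\mm$-integrable.
By dominated convergence, we may then replace the limits of $2^k|E_i|/\ell$ by
their actual values. For $\iota=2$ the integrand is now
$G(T)\Pi_\varphi(2^kW/\ell)$. The same is true for $\iota=1$ when $u_0>2$, since
then $\Cal L(\zeta)=\int(1-\zeta^{g_1})$. When $u_0=2$ the term $\iota=1$
vanishes, because $f(1)=0$ if $T<1$. Adding the two terms completes the proof.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

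For the terms retained below, $Z\asymp1$ and $D=\beta L+o(\sqrt L)$. Hence
$\lam_1=\lam_0$ and $\PP(N(M)=k)\sim(2\pi\lam_0L)^{-1/2}$. We shall use Poisson
summation in the form
\begin{equation}\label{poisson}
\sum_{k\in\mathbb Z}(2^kc)^{-s_0}P(2^kcW)
=\frac1{\log2}\sum_{j\in\mathbb Z}c^{2\pi ij/\log2}\,W^{s_j}
\int_0^\infty P(t)\,t^{-s_j-1}\dd t,
\end{equation}
where the $s_j$ are formed with $\lam_0$.

\begin{proof}[Proof of Theorem \ref{T1}]
Here $\beta L=\frac12\log w\to\infty$. The weights
$\tau(a)^sa^{-1}(\log w)^{-\lam_*}$ majorize $\varpi(a)$ and have total mass
$\asymp1$. With respect to them, $\alpha$ and $\log\tau(a)/\log_2w$ have bounded
moments of all orders, and the $a$ with $P^+(a)>w$ have mass $o(1)$. Also
$|D-\beta L|\le\log\tau(a)+\log_2w+1$. Therefore $\Cal S\ll\beta L$.

Call $(a,\vt)$ \emph{typical} if it is regular, $P^+(a)\le w$, $\alpha\le B_1$
and $\log\tau(a)\le(\log_2w)^2$. By the above and Lemma~\ref{regular} with
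$A=w^{B_1}$, the other pairs have mass at most $\eps_{B_1}+o(1)$. By \eqref{up1}
and the Cauchy--Schwarz inequality, they may be discarded from the terms with
$|\log Z|\le B$ on letting $B_1\to\infty$.

For typical pairs we have $D\sim\beta L$, $\sigma=\eta\tau(a)$ and
$\Pi_\varphi(2^kW/\ell)=P_\varphi(ZW)$, where
$P_\varphi(t)=\EE\varphi(\Po(t))$. Propositions \ref{tail} and \ref{main} now give
\begin{multline*}
\frac{(\log y)^{Q(\lam)}\sqrt{2\pi\lam L}}{\beta x}\,H_\varphi\\
=\sum_{P^+(a)\le w}\frac{\tau(a)^s}{a(\er^\gamma\log w)^\lam}
\int\sum_{k:\,|\log Z|\le B}Z^{-s_0}P_\varphi(ZW)\dd\mm(W)+O(\eps_B)+o(1),
\end{multline*}
where now $Z=\tau(a)2^{k-\lam L}$.

The left side is bounded, by Proposition~\ref{tail} and \eqref{up1}. Since
$0<s_0<r$, the sum over all $k\in\mathbb Z$ is $\asymp W^{s_0}$, and the truncated
sum is $\gg W^{s_0}$ when $|\log W|\le B-1$. Hence $\widehat\mm(s_0)<\infty$, and
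we may complete the sum. In \eqref{poisson} the integral is $\Gamma(r-s_j)/r!$ if
$\varphi=\one_{\{r\}}$, and $\Gamma(2-s_j)/s_j$ if $\varphi=\one_{[2,\infty)}$. By
Mertens' formula,
\[
\sum_{P^+(a)\le w}\frac{\tau(a)^{s+2\pi ij/\log2}}{a(\er^\gamma\log w)^\lam}
\to C(s_j).
\]
Thus $H_\varphi(\log y)^{Q(\lam)}\sqrt L/(\beta x)
=\Phi_\varphi(\lam_0,u_0,\lam L)+o(1)$, where $\Phi_\varphi$ is the series
\eqref{Phi} or its analogue. At $\lam_0=\lc$ it is formed with the measure $\mm$
of Section~\ref{S5}. This holds along every sequence with convergent parameters,
and every parameter point arises from such a sequence. A diagonal argument
therefore shows that $\Phi_\varphi$ is continuous and that the formula is uniform.

We have $\Phi_\varphi\asymp\widehat\mm(s_0)$, so it remains to show that
$\mm\ne0$. For $\lam_0<2$, this follows on comparing the case
$\varphi=\one_{[1,\infty)}$ with \eqref{ford}.

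Let $\lam_0\ge2$, and now write $\lam,\beta,u$ for the limiting values. Take
$a=1$, and let $E'$ be either of the two intervals forming $E$. By
Lemma~\ref{pivot} and the Cauchy--Schwarz inequality,
$\EE'(\nu_h(E')/Z)^{3/2}\ll U^2J^{1/2}$ for large $y$. By \eqref{b4} and
Lemma~\ref{limit}, the variables $\mu*\chi_h(\xi)$, for $\xi=1$ and $\xi=u-1$, are
then bounded in $L^{3/2}$. So they converge to $f(\xi)$ in $L^1$.

Splitting the points according to $\epsilon_i$ gives two independent Poisson
processes of rate $\lam/2$. For each, the sum of the $\er^{-v_i}$ has a
generalized Dickman density $\mathrm p$, which is continuous and positive on
$(0,\infty)$. It follows that
\begin{equation}\label{first}
\frac{\beta\,\widehat\mm(1)}{\er^{\gamma\lam}}
=\mathrm p(1)\int_0^\infty\mathrm p(t)\,\ob(u-1-t)\dd t
+\frac{\mathrm p(1)}u\int_{u-2}^{u-1}\mathrm p
+\frac{\mathrm p(u-1)}u\int_0^1\mathrm p,
\end{equation}
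and this is positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C5}]
For $\lam=2$ we have $C(1)=1$ and $\mathrm p=\er^{-\gamma}\varrho$, where
$\varrho$ is Dickman's function. The identities $\varrho*\ob=1-\varrho$ and
$t\varrho(t)=\int_{t-1}^t\varrho$ reduce \eqref{first} to
$\beta\,\widehat\mm(1)=1$. So the term $j=0$ of $\beta\Phi_2^*$ is
$1/(2\sqrt\pi\log2)$. Also $|C(s_j)\widehat\mm(s_j)|\le\widehat\mm(1)$. Since
$|\Gamma(1-it)|^2=\pi t/\sinh\pi t$, we find
$\sum_{j\ne0}|\Gamma(2-s_j)/s_j|<1.1\cdot10^{-6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We also allow $\kappa_0=0$. Here $\lam_*=\lc$ and
$\Cal K=\eta^s\ell^{-\delta}$, and we already know that
$0<\widehat\mm(s)<\infty$. Put
\[
\Cal S_0=1+\sum_{P^+(a)\le w}\varpi(a)(1+|D|).
\]
Since $\sigma(a)\le\sigma(ca)\le\tau(c)\sigma(a)$, multiplying $a$ by $c$
multiplies $\varpi(a)(1+|D|)$ by $O(\tau(c)^2/c)$. Expanding $\log a$ as a sum
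over the prime powers dividing $a$, we deduce that
\[
\sum_{P^+(a)\le w}\varpi(a)\,\alpha^2(1+|D|)\ll\Cal S_0 .
\]
Taking for $c$ the squarefull part formed by the primes exceeding $w$, we see
that the $a$ with $P^+(a)>w$ contribute $o(\Cal S_0)$ to $\Cal S$. Thus
$\Cal S\ll\Cal S_0$, and the terms with $\alpha>B_1$ contribute at most
$(\eps_{B_1}+o(1))\Cal S_0$.

Let $\tau^+(a)$ be the number of intervals $(2^i,2^{i+1}]$ containing a divisor
of $a$. Corollary~5 of \cite{F} states that its mean value up to $X$ is
$\asymp(\log X)^{1-\delta}(\log_2X)^{-3/2}$. We have $\sigma(a)\ll\tau^+(a)$ and
$s-\lc-1=\delta-2$. Hence the terms with $\alpha\le B_1$ and $D\le\log_3w$
contribute to $\Cal S$
\[
\ll_{B_1}(\log_3w)(\log_2w)(\log w)^{\delta-2}
\sum_{a\le w^{B_1}}\frac{\tau^+(a)}a=o(1).
\]

Proposition~\ref{main} applies to the remaining $a$. Since
$\Pi_\varphi(2^kW/\ell)\le\min(1,ZW)$, we may afterwards restore the omitted $a$
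and $k$. With Proposition~\ref{tail}, this gives
\begin{equation}\label{crit}
\frac{(\log y)^\delta L^{3/2}}x\,H_\varphi=\Psi_{\varphi,w}+o(\Cal S_0),
\end{equation}
where, with $\log^+=\max(\log,0)$,
\[
\Psi_{\varphi,w}=\sum_{P^+(a)\le w}
\frac{\sigma^s\log^+(\log w/\sigma)}{\sqrt{2\pi\lc}\,a(\er^\gamma\log w)^{\lc}}
\int_0^1\!\!\int\sum_{k\in\mathbb Z}Z^{-s}\,\Pi_\varphi(2^kW/\ell)
\dd\mm(W)\dd\vt .
\]
For $\varphi=\one_{[1,\infty)}$ the inner sum is $\asymp W^s$, so
$1+\Psi_{\varphi,w}\gg\Cal S_0$. As $\Cal S_0$ does not depend on $x$, we may take
$x\ge y^2$ and conclude from \eqref{ford} that $\Cal S_0\ll1$. The error in
\eqref{crit} is therefore $o(1)$.

This is true for every choice of $w\to\infty$ with $w\le\ell$. Consequently the
difference between the left side of \eqref{crit} and $\Psi_{\varphi,w}$ tends to
$0$ if we let $y\to\infty$ first and $w\to\infty$ afterwards. For fixed $w$, we
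may replace $\eta,\kappa$ by $\eta_0,\kappa_0$, on the understanding that
$\Cal L(\zeta)=\int(1-\zeta^{g_1})$ if $\kappa_0\in\{0,\infty\}$. Then
$\Psi_{\varphi,w}$ becomes a continuous $1$-periodic function of $L/\log2$, up to
$o(1)$. Taking a sequence for which $L/\log2$ is dense modulo $1$, we see that
these functions converge uniformly as $w\to\infty$. By \eqref{poisson}, the limit
for $\varphi=\one_{\{r\}}$ is
\begin{multline}\label{Psi}
\Psi_r(t)=\lim_{w\to\infty}\sum_{j\in\mathbb Z}
\frac{\Gamma(-s_j)\,\widehat\mm(s_j)\,\er^{-2\pi ijt}}
{\sqrt{2\pi\log2}\,(\er^\gamma\log w)^{\lc}}\\
\times\sum_{P^+(a)\le w}\frac1a\log^+\frac{\log w}{\sigma(a)}
\int_0^1[\zeta^r]\,\Cal L(\zeta)^{s_j}\dd\vt .
\end{multline}
For $\Psi_2^*$, replace $[\zeta^r]$ by $-[\zeta^0]-[\zeta^1]$.

It remains to prove that $\Psi_r>0$, for then $\Psi_2^*\ge\Psi_2>0$ too. We have
\[
\Pi_{\{r\}}(t)=\sum_{q\le r}c_q\,\PP\big(\Po(t\Cal L(0))=q\big),
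\]
with $c_q\ge0$ independent of $t$. So the sum over $k$ in $\Psi_{\varphi,w}$ is
$\asymp W^s\sum c_q$. If $\kappa_0\in\{0,\infty\}$, the order of $\Psi_r$ thus
depends on $u_0$ only through $\widehat\mm(s)$. Positivity in these cases follows
from the case $u_0=\infty$, where $H_r\asymp H$ by Theorems 4 and 5 of \cite{F}.
Finally, suppose that $\Psi_r(t)=0$ for some $\kappa_0\in(0,\infty)$. Since $H_r$
increases with $x$, the same holds for all smaller positive $\kappa_0$. By a
diagonal argument it holds for $\kappa_0=0$, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S7}

Let $\varphi$ be the indicator function of $\{2\}$ or of $[2,\infty)$, so that
\begin{equation}\label{bonf}
\binom i2-3\binom i3\le\varphi(i)\le\binom i2 .
\end{equation}

Suppose first that $\beta\ge\beta_1:=10C_0+2$; here $\beta$ need not be bounded.
An interval of length $h\ge1$ contains $3h^2/\pi^2+O(h\log2h)$ coprime pairs
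$f_1<f_2$, by M\"obius inversion. Writing $d_i=vf_i$ with $v=(d_1,d_2)$, and using
$x\ge y^2$, we get
\[
\sum_{y<d_1<d_2\le z}\Big\lfloor\frac x{[d_1,d_2]}\Big\rfloor
=(1+O(\eta))\frac3{\pi^2}\,x\eta^2\sum_{v\le z-y}\frac1v+O(x\eta^2).
\]
By \eqref{bonf} and \eqref{cl2}, the theorem follows in this case.

Now let $\beta$ be bounded, and use \eqref{basic} with $\lam_*=\min(\lam,4)$. Put
\[
\Sigma=\sum_{k\le\lam L}\PP(\Po(\lam_*L)=k)\,(\lam_*/4)^{\lam L-k}.
\]
Direct computation gives
$\Cal K\Sigma\sim\eta^2(\log y)\,\PP(\Po(4L)\le\lam L)$. By the local limit
theorem, $\Sigma\asymp1/(1+(4-\lam_*)\sqrt L)$, so that $\Sigma\sqrt L\to\infty$.
As $\Cal K=\eta^2\ell^{1+o(1)}$, \eqref{irr} allows us to discard the irregular
pairs.

For regular pairs, \eqref{mom} gives $\Cal E\ll\min(1,Z^2)\,\EE_k[U^2J]$, and we
note that $Z^{-s}\min(1,Z^2)\le1$. By \eqref{b4} with $\rho=2$ and H\"older's
inequality, the terms with $|k-\lam_*M|>L^{2/3}$ contribute $o(\Sigma)$ to the
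integral in \eqref{basic}. For the other $k$ we have $k/M\to4$ and
$\EE_k[U^2J^2]\ll1$, so that $\Cal E\ll\min(1,Z^2)$. The sum over $k$ is thus
$\ll\Sigma$ for each $a$, and we may restrict to typical pairs, defined as in
Section~\ref{S6}.

For fixed $\eps$, the terms with $Z>\eps$ contribute
$O_\eps(L^{-1/2})=o(\Sigma)$. For typical pairs, $Z=2^{k-k_a}$ with a real number
$k_a=\lam L+o(\sqrt L)$. Hence the local limit theorem gives
\begin{equation}\label{sumk}
\sum_{k:\,Z\le\eps}\PP(N(M)=k)\,Z^{2-s}\sim\Sigma .
\end{equation}

It remains to evaluate $\Cal E$ for typical pairs when $Z\to0$ and $k/M\to4$. Let
$E_\iota=\{g_\iota>0\}$, so that $X_\iota=\nu_0(E_\iota)$. By \eqref{bonf} and
\eqref{mom}, we may replace $\varphi(X_\iota)$ by $\binom{X_\iota}2$ with an error
$O(Z^3)$. Since $\EE_k[U^2J^2]\ll1$, the event $J>B$ contributes $\ll Z^2/B$ to
the expectations of $\binom{X_\iota}2$ and of $\nu_h(E_\iota)^2$, for any fixed
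$h$ and large $y$. So Lemma~\ref{compare} holds for $q=2$ without the condition
$J\le B$.

Together with Lemma~\ref{limit}, it shows first that the variables
$\mu*\chi_h(\xi)$ for the rate $4$ converge to $f(\xi)$ in $L^2$, for the relevant
$\xi\in\{1,u_0-1\}$. It then shows, on bounding $G_\iota$ above and below by
Lipschitz functions of $T_y$, that $\Cal E/Z^2$ tends to a limit depending only on
$u_0$. This limit is half the expectation in \eqref{defm}, with rate $4$ and
$\psi(W)=W^2$.

The total weight $\varpi$ of the typical pairs tends to the absolute constant
$6\er^{4\gamma}/\pi^2$ as $y\to\infty$ and then $B_1\to\infty$. By \eqref{sumk} we
obtain
\[
H_\varphi=(c(u_0)+o(1))\,x\eta^2(\log y)\,\PP(\Po(4L)\le\lam L),
\]
where $c(u_0)$ depends on $u_0$ alone. Taking $\beta=\beta_1$ and comparing with
the first case, we find that $c(u_0)=3/\pi^2$. Since $\log(z-y)\sim\log y$ when
$\beta$ is bounded, the proof is complete. \qed

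\end{document}
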